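\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[breakable]{tcolorbox}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{observation}[lemma]{Observation}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}

\newcommand{\Ot}{\widetilde{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\gap}{\mathrm{gap}}
\newcommand{\err}{\mathrm{err}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\step}[1]{\par\smallskip\noindent\underline{#1}:}
\newenvironment{tbox}{\begin{tcolorbox}[breakable,colback=white,arc=0pt,boxrule=1pt]}{\end{tcolorbox}}

\title{Exact Minimum-Cost Flow in Graph Streams:\\ Slightly Superlinear Space and Sub-square-root Passes}
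\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a deterministic streaming algorithm for exact minimum-cost flow on $n$-vertex digraphs with polynomially bounded integer capacities and costs. For every $S$ between $n$ and $n^2$, it uses $\Ot(S)$ space and $\Ot(n/\sqrt S)$ passes. Hence $n^{1+\delta}$ space is enough for polynomially fewer than $\sqrt n$ passes, and $n^{\delta}$ passes are enough for truly subquadratic space, for every constant $\delta>0$. The best previous algorithm \cite{BSW26} uses $\Ot(n^{3/2})$ space and $\Ot(\sqrt n)$ passes. In that space, ours makes $\Ot(n^{1/4})$ passes.
\end{abstract}

\tableofcontents

\section{Introduction}

Minimum-cost flow contains maximum flow, weighted bipartite matching and optimal transport as special cases. We study it in the streaming model, where an algorithm reads the edges of an $n$-vertex digraph in an arbitrary order, possibly many times. The two resources are the \emph{space}, which is the number of bits the algorithm remembers, and the number of \emph{passes} over the edges.

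With $\Ot(n^2)$ space\footnote{$\Ot(\cdot)$ hides factors polynomial in $\log(nW)$, where $W$ bounds the capacities and the absolute costs.} the whole graph fits in memory and one pass is enough. With polynomially less space, the known approach simulates an interior point method, and spends at least one pass on each of its roughly $\sqrt n$ iterations. Additional memory does not shorten such a simulation. This leaves a basic question.
\begin{quote}
\emph{Can maximum flow or minimum-cost flow be solved exactly in $n^{1/2-\Omega(1)}$ passes and $n^{2-\Omega(1)}$ space?}
\end{quote}
We show that the answer is yes, and that any polynomial amount of space beyond $n$ suffices.

\subsection{Prior Work and Background}

\paragraph{Background on Streaming Matchings and Flows.}
Bipartite matching has been a central problem in graph streams since the work of Feigenbaum et al.~\cite{FKMSZ05}. Assadi, Jambulapati, Jin, Sidford and Tian~\cite{AJJST22} solve it exactly in $\Ot(n)$ space and $n^{3/4+o(1)}$ passes. They find a $(1-\eps)$-approximation in $\Ot(1/\eps)$ passes and finish with $\eps n$ reachability computations. Hoppenworth, Li, Mahabadi and Tarnawski~\cite{HLMT26} recently brought reachability and shortest paths down to $n^{1/3+o(1)}$ passes in $\Ot(n)$ space, and substituting their algorithm gives $n^{2/3+o(1)}$ passes for matching. No reachability algorithm can take this scheme below $\sqrt n$ passes, because $1/\eps+\eps n\ge 2\sqrt n$.

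For general capacities and costs, van den Brand, Song and Weng~\cite{BSW26} use an interior point method to obtain $\Ot(n^{3/2})$ space and $\Ot(\sqrt n)$ passes. The pass bound reflects the iteration bound of Lee and Sidford~\cite{LS14}. We know of no earlier $n^{1/2-\Omega(1)}$-pass algorithm for capacitated maximum flow in $n^{2-\Omega(1)}$ space, or even for bipartite matching in $n^{3/2-\Omega(1)}$ space.

\paragraph{Background on Pruning.}
Our starting point is a recent result on parallel algorithms. Ashvinkumar, Bernstein, Probst Gutenberg and Saranurak~\cite{ABPGS26} revisit the shortcut sets of Jambulapati, Liu and Sidford~\cite{JLS19}. They show by Cauchy--Schwarz that the recursion creates only $n^{1/2+o(1)}/\sqrt x$ subproblems of size at least $x$ along any path. They then \emph{prune} the subproblems of size below $\varrho^2$, in the simplest version by recording the $\varrho^2$ nearest vertices of every vertex. This buys $n^{1/2+o(1)}/\varrho$ hops for $\Ot(n\varrho^2)$ edges. Their paper concerns reachability and shortest paths. We carry the same two-part strategy over to a continuous method for flows, and obtain the same tradeoff.

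\subsection{Our Results}

We state the result for circulations. Maximum flow, minimum-cost flow with demands, maximum-weight bipartite matching and optimal transport reduce to this problem by adding $O(1)$ vertices and $O(n)$ edges.

\begin{theorem}[Streaming Minimum-Cost Flow]\label{thm:main}
Let $1\le\varrho\le\sqrt n$. There is a deterministic algorithm with $\Ot(n\varrho^2)$ space and $\Ot(\sqrt n/\varrho)$ passes that, given a simple digraph with integer capacities in $[1,W]$ and integer costs in $[-W,W]$, computes an integral minimum-cost circulation.
\end{theorem}

An optimal circulation may use $\Omega(n^2)$ edges, so the output is an $\Ot(n)$-bit string. From this string and the endpoints, capacity and cost of an edge, one can compute the flow on that edge. One further pass therefore reports the flow edge by edge, together with its cost. Table~\ref{tab} lists some points on the tradeoff.

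\begin{table}[ht]
\centering
\begin{tabular}{|l|c|c|l|}
\hline
Problem & Space & Passes & Reference\\
\hline\hline
Bipartite matching & $\Ot(n)$ & $n^{2/3+o(1)}$ & \cite{AJJST22} with \cite{HLMT26}\\
Minimum-cost flow & $\Ot(n^{3/2})$ & $\Ot(n^{1/2})$ & \cite{BSW26}\\
\hline
Minimum-cost flow & $\Ot(n^{1+\delta})$ & $\Ot(n^{1/2-\delta/2})$ & Theorem~\ref{thm:main}\\
Minimum-cost flow & $\Ot(n^{3/2})$ & $\Ot(n^{1/4})$ & Theorem~\ref{thm:main}\\
Minimum-cost flow & $\Ot(n^{2-\delta})$ & $\Ot(n^{\delta/2})$ & Theorem~\ref{thm:main}\\
\hline
\end{tabular}
\caption{Space and passes for polynomially bounded capacities and costs.}\label{tab}
\end{table}

Every summary that the algorithm computes in a pass can be merged across machines. This gives the same tradeoff for massively parallel computation (MPC).

\begin{corollary}[MPC Minimum-Cost Flow]\label{cor:mpc}
Let $n\le S\le n^2$. Suppose the edges are distributed over machines that can each store, send and receive $\Ot(S)$ bits per round. Then a minimum-cost circulation can be computed deterministically in $\Ot(n/\sqrt S)$ rounds.
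\end{corollary}

The results have two limitations. At $\varrho=1$ the pass bound is still $\Ot(\sqrt n)$. Also, we do not bound the computation time between passes: as written, the algorithm minimizes convex functions held in memory by exhaustive search. All working memory is counted in the space bound.

\paragraph{Related Work.}
Testing for a perfect matching in $p$ passes needs $n^{1+\Omega(1/p)}/p^{O(1)}$ space~\cite{GO16}. Minimum $s$-$t$ cut with weights exponential in $p$ needs $\Omega(n^2/p^5)$ space~\cite{ACK19}. In simple undirected unweighted graphs, a minimum $s$-$t$ cut can be found in two passes and $\Ot(n^{5/3})$ space~\cite{RSW18}.

We borrow several ideas besides that of \cite{ABPGS26}. Trading stored near neighbors for rounds goes back to Spencer~\cite{Spe97}, and Elkin~\cite{Elk17} used it in streams. Our step-size calculation is a variant of the short-step analysis of path following~\cite{Ren88}. Improving a solution through a coarse model of the residual function is the method of box-constrained Newton steps~\cite{CMTV17,ALOW17} and of iterative refinement~\cite{AKPS19}. Grouping edges by scale and decomposing each group into expanders is familiar from~\cite{BLN20}. Perturbing costs so that the tight edges have large girth is an idea of Fenner, Gurjar and Thierauf~\cite{FGT16}.

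\subsection{Organization}
Section~\ref{sec:prelim} fixes notation and Section~\ref{sec:overview} explains the ideas informally. Section~\ref{sec:solver} contains the pruning argument, stated for a class of convex problems. Section~\ref{sec:flow} reduces minimum-cost flow to that class. Section~\ref{sec:open} lists open problems.

\section{Preliminaries}\label{sec:prelim}

\paragraph{Graphs and Numbers.}
The input $G=(V,E)$ has $n\ge2$ vertices and $m\le n^2$ edges. It has no loops or parallel edges, but may contain both $vw$ and $wv$. Edge $e$ has capacity $u_e$ and cost $c_e$. We set $L=C\lceil\log_2(nW)\rceil$ for a large absolute constant $C$, so that $L\ge1000$ and $(nW)^{10}L^{20}\le2^L$. We write $t^+=\max\{t,0\}$ and $t^-=\max\{-t,0\}$.

\paragraph{Circulations and Potentials.}
A circulation is a vector $x$ with $0\le x_e\le u_e$ that conserves flow at every vertex. The \emph{tension} of $e=vw$ under a potential $y\in\RR^V$ is $t_e(y)=y_w-y_v-c_e$. Fix an integral optimal circulation $x^*$. Shortest-path distances in its residual graph, measured from a new source joined to all vertices at cost zero, give an integral potential $y^*$ with $\|y^*\|_\infty\le nW$. The tensions $t^*_e=t_e(y^*)$ are integers with $|t_e^*|\le2nW$, and
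\begin{equation}\label{eq:cs}
t^*_e>0\ \Longrightarrow\ x^*_e=u_e,\qquad\qquad t^*_e<0\ \Longrightarrow\ x^*_e=0.
\end{equation}
Any circulation that satisfies \eqref{eq:cs} in place of $x^*$ is optimal. The algorithm does not know $x^*$ or $y^*$.

\paragraph{Convexity.}
Let $D:\RR\to\RR_{\ge0}$ be convex with $D(0)=0$. We often use that $D(\theta x)\le\theta D(x)$ for $0\le\theta\le1$, and that $D(x)+D(x')\le D(x+x')$ whenever $xx'\ge0$. The second property is called \emph{superadditivity}.

\paragraph{The Regularizer.}
Let $\phi(x)=(1+|x|)\ln(1+|x|)-|x|$ and $R(a)=\sum_i\phi(a_i)$. Then $\phi\ge 0$ and
\[
|\phi'(x)|=\ln(1+|x|),\qquad \phi''(x)=\frac1{1+|x|},\qquad |x|-1\le\phi(x)\le|x|\ln(1+|x|).
\]

\paragraph{Sparsifiers.}
The only external algorithm we need is spectral sparsification~\cite{BSS12}, run in a stream by merge-and-reduce (see~\cite{McG14}). Each reduce step can be done deterministically in small working space~\cite{DMVZ20}.

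\begin{proposition}\label{prop:sparsify}
Consider a stream of $\poly(n)$ undirected edges $ij$ on $N\le\poly(n)$ vertices, with nonnegative $\poly(L)$-bit weights $w_{ij}$. One deterministic pass in $\Ot(N)$ space produces a graph with $\Ot(N)$ edges and nonnegative weights $w'_{ij}$ such that, for all $\alpha\in\RR^N$,
\[
\sum w_{ij}(\alpha_i-\alpha_j)^2\le\sum w'_{ij}(\alpha_i-\alpha_j)^2\le2\sum w_{ij}(\alpha_i-\alpha_j)^2 .
\]
In particular, the same inequalities hold for the weight of every cut.
\end{proposition}

\paragraph{Precision.}
Real numbers are stored with $B$ fractional bits, where $B$ is a sufficiently large polynomial in $L$ that is chosen last. A quantity is \emph{moderate} if its absolute value is at most $2^{\poly(L)}$. It is \emph{negligible} if its absolute value is at most $2^{\poly(L)-\Omega(B)}$. In both cases the polynomial does not depend on $B$. A moderate multiple of a negligible quantity is negligible.

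\section{High-Level Overview}\label{sec:overview}

\subsection{Summary of Prior Work}
The argument of \cite{ABPGS26} has two parts. First, subproblems form a tree in which the square root of the size is, up to a constant per level, subadditive. A root of size $n$ then has about $\sqrt{n/T}$ descendants of size at least $T$. Second, a subproblem of size $T$ involves only $T$ vertices. Lists of $T$ near neighbors resolve it, although the lists were built without knowing which vertices it involves.

\subsection{Summary of Our Main Result}

\paragraph{A Subproblem Tree for Flows.}
Consider a smoothed dual objective $F(a)$, which is a sum of convex functions of differences $a_i-a_j$, one for each edge. Suppose the coordinates are scaled so that the optimum has $\ell_1$ norm $\Ot(n)$. We follow the minimizer of $F+\lambda R$ as $\lambda$ decreases. A subproblem is an interval of values of $\lambda$. Its size is the error, divided by $\lambda$, of the old minimizer in the new objective. By Cauchy--Schwarz, the bound on the size falls quadratically with the length of the interval. So $\Ot(\sqrt{n/T})$ intervals of size $T$ cover the path.

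\paragraph{Pruning Small Subproblems.}
Suppose for simplicity that every coordinate is $O(1)$. In a subproblem of size $T$, only $\Ot(T)$ coordinates move appreciably. Call them \emph{movers}. A spectral sparsifier describes the small motions of all other coordinates. An edge between a mover and a non-mover behaves like a function of one variable, and such functions can be added up at each coordinate during a pass.

The difficulty is an edge between two movers. If we treat its two ends separately, we pay for stretching it even when its ends move together. We therefore let each coordinate store the $\Ot(T)$ incident edges that would resist its motion most. These lists are longer than the number of movers, so most stored edges lead to non-movers and really are stretched. Their cost pays for the overestimate on the unstored edges. As in \cite{ABPGS26}, the lists do not depend on who the movers are. Two passes then remove a constant fraction of the error, so a subproblem of size $T$ takes $\Ot(1)$ passes.

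\paragraph{Finding the Coordinates.}
We obtain the $\ell_1$ bound by scaling. The smoothed edge functions contain a weak barrier, which makes the current tension of a typical edge a good unit of length for its optimal tension. An expander decomposition turns this bound on edges into a bound on vertices, for at least half of the edges. Logarithmically many repetitions handle all edges, and produce coordinates that are valid at twice the accuracy.

\section{Path Following with Pruning}\label{sec:solver}

This section proves Theorem~\ref{thm:solver} below, which does not refer to flows.

\subsection{Regular Instances and the Subproblem Tree}

An \emph{instance} has $N$ coordinates, an affine subspace $\cA\subseteq\RR^N$ described in $\Ot(N)$ bits of memory, and a stream of \emph{arcs} $e=(i,j)$ with $i\ne j$. At most two arcs join any pair of coordinates. Each arc has a twice continuously differentiable function $h_e:\RR\to\RR$ with $h_e''>0$. For any vector $a$ and arc $e=(i,j)$, write $a_e=a_i-a_j$. Let $Q=L^{12}$.

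\begin{definition}
An instance is \emph{regular} if the following hold for all arcs $e$ and all $\tau\in\RR$.
\begin{itemize}
\item[(R1)] If $|\tau'-\tau|\le(1+|\tau|)/Q$, then $\frac12h_e''(\tau)\le h_e''(\tau')\le2h_e''(\tau)$.
\item[(R2)] If $0<\ell\le2^L$, then $\int_{\tau-\ell}^{\tau}h_e''\le Q\int_\tau^{\tau+\ell}h_e''$.
\item[(R3)] At moderate arguments, $h_e,h_e',h_e''$ are moderate and can be evaluated to negligible error when $e$ is read. Every point of $\cA$ with moderate entries is at negligible distance from a point of $\cA$ described by $O(N)$ moderate parameters with $B$ fractional bits.
\end{itemize}
\end{definition}

For $\lambda>0$ define
\[
F(a)=\sum_eh_e(a_e),\qquad \Psi_\lambda=F+\lambda R,\qquad a^\lambda=\arg\min_{a\in\cA}\Psi_\lambda(a),\qquad \gap_\lambda(a)=\frac{\Psi_\lambda(a)-\Psi_\lambda(a^\lambda)}{\lambda}.
\]
The minimizer exists and is unique, since $F$ is convex and $R$ is strictly convex with superlinear growth.

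\begin{theorem}[Path Following with Pruning]\label{thm:solver}
Consider a regular instance and parameters with $N\le M\le2^L/100$ and $1\le T\le M$. Let $\lambda_0$ and $1/\lambda_0$ be positive and moderate, and suppose $R(a^\lambda)\le M$ for all $\lambda\ge\lambda_0$. Then a point of $\cA$ at negligible distance from $a^{\lambda_0}$ can be found deterministically in $\Ot(MT)$ space and $\Ot(\sqrt{M/T})$ passes.
\end{theorem}

We assume these hypotheses for the rest of the section, and consider only moderate $\lambda\ge\lambda_0$. The nodes of the \emph{subproblem tree} are intervals $[\lambda,\lambda']$, and each node is split at its geometric midpoint. The task at a node is to get from $a^{\lambda'}$ to $a^\lambda$. Its \emph{size} is $\gap_\lambda(a^{\lambda'})$. A node is \emph{small} if its size is at most $T/2$, and \emph{large} otherwise.

\begin{observation}\label{obs:gap}
We have $\|a^\lambda\|_1\le2M$. For $a\in\cA$ and $\delta=a^\lambda-a$,
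\begin{equation}\label{eq:gap}
\sum_i\frac{\delta_i^2}{1+\max\{|a_i|,|a_i^\lambda|\}}\le2\,\gap_\lambda(a).
\end{equation}
If $\gap_\lambda(a)\le M$, then $\|\delta\|_1\le4M$ and $\|a\|_1\le6M$.
\end{observation}
\begin{proof}
The first claim follows from $|x|\le\phi(x)+1$. The gradient of $\Psi_\lambda$ at $a^\lambda$ is orthogonal to $\delta$. So Taylor's theorem, the convexity of $F$ and the formula for $\phi''$ give \eqref{eq:gap}. The denominators in \eqref{eq:gap} sum to at most $3M+\|\delta\|_1$. If $\gap_\lambda(a)\le M$, Cauchy--Schwarz gives $\|\delta\|_1^2\le2M(3M+\|\delta\|_1)$, and hence $\|\delta\|_1\le4M$.
\end{proof}

\subsection{Large Nodes are Few}

\begin{lemma}\label{lem:few}
If $\lambda'=(1+\gamma)\lambda$ with $\gamma>0$, then $\gap_\lambda(a^{\lambda'})\le10\gamma^2L^2M$.
\end{lemma}
\begin{proof}
Write $a=a^{\lambda'}$, $\delta=a^\lambda-a$ and $g=\gap_\lambda(a)$. The vector $\nabla\Psi_{\lambda'}(a)$ is orthogonal to $\delta$, and $\|\nabla R(a)\|_\infty\le\ln(1+2M)\le L$. By convexity,
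\[
\lambda g\le-\ip{\nabla\Psi_\lambda(a)}{\delta}=\gamma\lambda\ip{\nabla R(a)}{\delta}\le\gamma\lambda L\|\delta\|_1.
\]
The denominators in \eqref{eq:gap} sum to at most $5M$, so $\|\delta\|_1^2\le10gM$ by Cauchy--Schwarz. Therefore $g^2\le10\gamma^2L^2Mg$.
\end{proof}

Thus every interval with $\gamma\le\sqrt{T/M}/(5L)$ is small. A root whose endpoints have moderate ratio therefore has only $\Ot(\sqrt{M/T})$ large descendants.

\subsection{Small Nodes Can be Pruned}

Fix $\lambda$ and a point $a\in\cA$ with $\gap_\lambda(a)\le T$. For each arc $e$ and coordinate $i$, define
\begin{align*}
D_e(x)&=h_e(a_e+x)-h_e(a_e)-h_e'(a_e)x,\\
\omega_e(r)&=h_e'(a_e+r)-h_e'(a_e-r),\\
d_i&=\lceil48Q^2T(1+|a_i|)\rceil.
\end{align*}
The function $D_e$ is convex and nonnegative, with $D_e(0)=0$. For each \emph{scale} $s\in\{1,2,4,\dots\}$, let $E_s$ be the set of arcs with $s\le1+|a_e|<2s$. Since $\|a\|_1\le6M$, at most $L$ scales are nonempty, and we ignore the others. Let $\mathcal R$ be the set of powers of two between $2^{-B}$ and $2^L$.

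\begin{tbox}
\textbf{\textsc{PrunedStep}}\\
\textbf{Input:} $\lambda$, and $a\in\cA$ with $\gap_\lambda(a)\le T$.\\
\textbf{Output:} A point $a'\in\cA$.
\begin{enumerate}
\item (First pass.) For each scale $s$, coordinate $i$ and radius $r\in\mathcal R$, store two lists. One holds the $8Qd_i$ arcs $(i,\cdot)\in E_s$ of largest $\omega_e(r)$. The other holds the $8Qd_i$ arcs $(\cdot,i)\in E_s$ of largest $\omega_e(r)$. If there are fewer such arcs, the list holds all of them. Let $E_s^+$ be the arcs of $E_s$ that appear in some list, and let $E_s^-=E_s\setminus E_s^+$.
\item (Second pass.) Compute $\nabla F(a)$. For each $s$, compute the quadratic form $P_s$ of a sparsifier of $E_s$ with weights $h_e''(a_e)$. For each $s$ and $i$, evaluate
\[
G_{s,i}(x)=\sum_{e=(i,\cdot)\in E_s^-}D_e(x)+\sum_{e=(\cdot,i)\in E_s^-}D_e(-x)
\]
at $x=0$ and at $x=\pm r$ for all $r\in\mathcal R$. Let $\widetilde G_{s,i}$ interpolate these values linearly.
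\item (In memory.) Let
\[
\Phi_s(\alpha,\beta)=2P_s(\alpha)+\frac12\sum_{e\in E_s^+}D_e(2\beta_e)+\frac14\sum_i\widetilde G_{s,i}(4\beta_i).
\]
Minimize, up to negligible error, the \emph{model}
\[
\ip{\nabla F(a)}{a'-a}+\lambda\bigl(R(a')-R(a)\bigr)+\sum_s\Phi_s(\alpha^s,\ a'-a-\alpha^s)
\]
over $a'\in\cA$ with $\|a'-a\|_\infty\le M$ and vectors $\alpha^s$ with $\|\alpha^s\|_\infty\le s/(4Q)$. Output $a'$.
\end{enumerate}
\end{tbox}

The lists hold $\Ot(\sum_id_i)=\Ot(MT)$ arcs. All other data, including the variables of the exhaustive search in Step~3, take $\Ot(N)$ space.

For the analysis, let $\delta=a^\lambda-a$. For a scale $s$, split $\delta=\alpha+\beta$, where $\alpha_i$ is the point of $[-s/(2Q),s/(2Q)]$ nearest to $\delta_i$. Call $i$ a \emph{mover} at scale $s$ if $\beta_i\ne0$.

\begin{lemma}\label{lem:movers}
At most $d_i$ arcs of $E_s$ join a given coordinate $i$ to another coordinate that is a mover at scale $s$.
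\end{lemma}
\begin{proof}
If a mover $j$ is joined to $i$ in $E_s$, then $1+|a_j|\le|a_i|+2s$ and $|\delta_j|>s/(2Q)$. Its term in \eqref{eq:gap} is at least $\delta_j^2/(1+|a_j|+|\delta_j|)$, which increases with $|\delta_j|$. So the term is at least
\[
\frac{s^2}{4Q^2(|a_i|+3s)}\ge\frac1{12Q^2(1+|a_i|)}.
\]
The terms sum to at most $2T$, and each $j$ accounts for at most two arcs.
\end{proof}

The next lemma is the central step. It says that the stored arcs pay for treating the two ends of every unstored arc separately.

\begin{lemma}[Pruning Lemma]\label{lem:prune}
For each scale $s$, up to a negligible additive error,
\begin{equation}\label{eq:prune}
\sum_{e\in E_s^+}2D_e(\beta_e/2)+\sum_{e=(i,j)\in E_s^-}\bigl(8D_e(\beta_i/8)+8D_e(-\beta_j/8)\bigr)\le\sum_{e\in E_s}D_e(\beta_e).
\end{equation}
\end{lemma}
\begin{proof}
A stored arc has \emph{surplus} $D_e(\beta_e)-2D_e(\beta_e/2)\ge0$. An unstored arc $e=(i,j)$ has \emph{excess} $8D_e(\beta_i/8)+8D_e(-\beta_j/8)-D_e(\beta_e)$. We show that the surpluses cover the excesses.

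If $\beta_i\beta_j\le0$, the excess is at most $D_e(\beta_i)+D_e(-\beta_j)-D_e(\beta_e)\le0$, by superadditivity. Assign each remaining unstored arc $(i,j)$ to $i$ if $\beta_i,\beta_j>0$, and to $j$ if $\beta_i,\beta_j<0$. Consider first a coordinate $i$ with $b:=\beta_i>0$.

\step{The excess of an arc assigned to $i$}
Since $-\beta_j/8=\frac18\beta_e+\frac78(-b/7)$, convexity gives $8D_e(-\beta_j/8)\le D_e(\beta_e)+7D_e(-b/7)$. Using $D_e(x)\le x\,(h_e'(a_e+x)-h_e'(a_e))$, the excess is at most
\[
8D_e(b/8)+7D_e(-b/7)\le b\,\omega_e(b/7).
\]
This is negligible if $b<7\cdot2^{-B}$. Otherwise, as $b\le4M$, there is $r\in\mathcal R$ with $b/7\le r<2b/7$. The excess is then at most $b\,\omega_e(r)$.

\step{The surplus of a stored arc from $i$ to a non-mover}
Here $\beta_e=b$. Since $[r,3r]\subseteq[b/7,6b/7]$, property (R2) gives
\[
D_e(b)-2D_e(b/2)=\int_0^b\min\{x,b-x\}\,h_e''(a_e+x)\,dx\ge\frac b7\int_{a_e+r}^{a_e+3r}h_e''\ge\frac{b\,\omega_e(r)}{7Q}.
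\]

\step{Charging}
Suppose some arc is assigned to $i$, and let $\omega$ be the largest value of $\omega_e(r)$ among such arcs. By Lemma~\ref{lem:movers} there are at most $d_i$ of them, so their total excess is at most $d_ib\,\omega$. They are unstored, so the list of arcs $(i,\cdot)$ for scale $s$ and radius $r$ is full. Every arc in it has $\omega_e(r)\ge\omega$, up to negligible rounding. By Lemma~\ref{lem:movers} again, at least $7Qd_i$ of the listed arcs lead to non-movers. Their total surplus is at least $d_ib\,\omega$.

Now consider a coordinate $j$ with $b:=-\beta_j>0$. An arc $(i,j)$ assigned to $j$ satisfies $\beta_i/8=\frac18\beta_e+\frac78(-b/7)$, and an arc from a non-mover to $j$ has $\beta_e=b$. So the same three steps apply, with the list of arcs $(\cdot,j)$. A stored arc is charged only if exactly one of its ends is a mover, and only by that end. Hence no surplus is used twice.
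\end{proof}

\begin{lemma}\label{lem:progress}
The output of \textsc{PrunedStep} satisfies $\gap_\lambda(a')\le\frac{63}{64}\gap_\lambda(a)$, up to a negligible additive error.
\end{lemma}
\begin{proof}
We omit negligible errors. By (R1), every $e\in E_s$ satisfies
\begin{equation}\label{eq:quad}
\tfrac14h_e''(a_e)x^2\le D_e(x)\le h_e''(a_e)x^2\qquad\text{for }|x|\le s/Q.
\end{equation}
For $|x|\le2^L$ we also have
\begin{equation}\label{eq:interp}
G_{s,i}(x)\le\widetilde G_{s,i}(x)\le\tfrac12G_{s,i}(2x).
\end{equation}
The left inequality is convexity. The right one holds up to a negligible error if $|x|<2^{-B}$. Otherwise there is an interpolation point $x'$ between $x$ and $2x$, and convexity gives $\widetilde G_{s,i}(x)\le(x/x')G_{s,i}(x')\le\frac12G_{s,i}(2x)$. The model evaluates $\widetilde G_{s,i}$ only on $[-8M,8M]$.

\step{The model is an upper bound}
Take any feasible choice in Step~3, and put $\beta^s=a'-a-\alpha^s$. For $e=(i,j)\in E_s$, convexity gives
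\[
D_e(a'_e-a_e)\le\tfrac12D_e(2\alpha^s_e)+\tfrac12D_e(2\beta^s_e),\qquad
\tfrac12D_e(2\beta^s_e)\le\tfrac14D_e(4\beta^s_i)+\tfrac14D_e(-4\beta^s_j).
\]
Use the second inequality on the unstored arcs. As $|2\alpha_e^s|\le s/Q$, the bounds \eqref{eq:quad} and \eqref{eq:interp} yield $\sum_{e\in E_s}D_e(a'_e-a_e)\le\Phi_s(\alpha^s,\beta^s)$. Hence the model is at least $\Psi_\lambda(a')-\Psi_\lambda(a)$.

\step{The model has a good point}
Let $\theta=1/64$. Choose $a'=a+\theta\delta$ and $\alpha^s=\theta\alpha$, where $\delta=\alpha+\beta$ is the split at scale $s$. This choice meets the norm constraints with room to spare for rounding. Since $|\alpha_e|\le s/Q$, Proposition~\ref{prop:sparsify} and \eqref{eq:quad} give
\[
2P_s(\theta\alpha)\le16\theta^2\sum_{e\in E_s}D_e(\alpha_e)\le\theta\sum_{e\in E_s}D_e(\alpha_e).
\]
Next, $\frac12D_e(2\theta\beta_e)\le\theta\cdot2D_e(\beta_e/2)$ by convexity, and $\frac14\widetilde G_{s,i}(4\theta\beta_i)\le\theta\cdot8G_{s,i}(\beta_i/8)$ by \eqref{eq:interp}. Summed over $e\in E_s^+$ and all $i$, these bounds equal $\theta$ times the left side of \eqref{eq:prune}. Therefore
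\[
\Phi_s(\theta\alpha,\theta\beta)\le\theta\sum_{e\in E_s}\bigl(D_e(\alpha_e)+D_e(\beta_e)\bigr)\le\theta\sum_{e\in E_s}D_e(\delta_e).
\]
The last step is superadditivity. It applies because $\alpha_i$ and $\beta_i$ are both nondecreasing functions of $\delta_i$, so that $\alpha_e\beta_e\ge0$.

Sum over $s$ and use the convexity of $R$. The model at this point is at most $\theta(\Psi_\lambda(a^\lambda)-\Psi_\lambda(a))=-\theta\lambda\,\gap_\lambda(a)$. The minimizer of the model does at least as well, and the upper bound completes the proof.
\end{proof}

\subsection{Assembling the Solver}

\begin{proof}[Proof of Theorem~\ref{thm:solver}]
Minimize $R$ over $\cA$ in memory, to negligible error, and call the result $a$. Both $a$ and every $a^\lambda$ have $\ell_1$ norm $O(M)$, so $|F(a)-F(a^\lambda)|$ has a moderate bound that does not depend on $\lambda$. Hence $\gap_{\lambda_{\max}}(a)\le1$ for a sufficiently large moderate $\lambda_{\max}$.

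Let $\gamma=\sqrt{T/M}/(5L)$. Decrease $\lambda$ from $\lambda_{\max}$ to $\lambda_0$ through $\Ot(1/\gamma)$ values, with consecutive ratios at most $1+\gamma$. At each value, replace $a$ by the output of \textsc{PrunedStep} $O(B)$ times. If the gap is at most $T$ on arrival, then by Lemma~\ref{lem:progress} it stays at most $T$ and becomes negligible. By Observation~\ref{obs:gap}, $a$ is then at negligible distance from $a^\lambda$. By Lemma~\ref{lem:few} and (R3), its gap at the next value is at most $0.4T$ plus a negligible amount, so the induction continues. There are $\Ot(\sqrt{M/T})$ calls in total, and each uses two passes and $\Ot(MT)$ space.
\end{proof}

\section{Streaming Minimum-Cost Flow}\label{sec:flow}

We now reduce minimum-cost circulation to $O(L^2)$ regular instances with $M=\Ot(n)$. Throughout this section, $\Lambda=L^5$ and $\eps=1/\Lambda$.

\subsection{Frames}

A \emph{frame} consists of a \emph{guess} $\bar x_e\in\{0,u_e\}$ for every edge, and a partition of $E$ into \emph{blocks}. Each block $X$ has a vertex set $V_X$ that contains the endpoints of its edges, a \emph{unit} $\sigma_X$ that is a power of two, and a reference potential $\bar y^X$ on $V_X$. We write $\sigma_e=\sigma_X$ for $e\in X$. A frame is stored implicitly, in $\Ot(n)$ bits from which the block and guess of an edge can be computed when the edge is read.

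The \emph{coordinates} of the frame are the pairs $(v,X)$ with $v\in V_X$. Given a potential $y$ and a shift $z_X$ for each block, put
\[
a_{v,X}(y,z)=\frac{y_v-\bar y^X_v-z_X}{\sigma_X}.
\]
These vectors form an affine subspace $\cA$, and we represent its points by $(y,z)$. For $e=vw\in X$,
\begin{equation}\label{eq:tension}
t_e(y)=t_e(\bar y^X)+\sigma_X(a_{w,X}-a_{v,X}).
\end{equation}
We measure the error of a guess $\bar x$ and a unit $\sigma$ on edge $e$ by
\[
\err_e(\bar x,\sigma)=|x_e^*-\bar x|\,(\sigma+|t_e^*|).
\]

\begin{definition}
Let $2^{-L}\le\Gamma\le2^{L-2}$. A \emph{$\Gamma$-frame} is a frame with the following properties.
\begin{itemize}
\item[(F1)] It has at most $\Lambda n$ coordinates. Every block $X$ has $2^{-2L}\le\sigma_X\le(2^L/\Gamma)^L$, and $|t_e(\bar y^X)|\le\sigma_X$ for all $e\in X$.
\item[(F2)] $\sum_e\err_e(\bar x_e,\sigma_e)\le\Lambda\Gamma$.
\item[(F3)] For some shifts $z^*$, the point $a^*=a(y^*,z^*)$ satisfies $\|a^*\|_1\le\Lambda n$.
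\end{itemize}
\end{definition}

\subsection{Smoothing the Edges}

Fix a $\Gamma$-frame and a \emph{barrier weight} $\mu_e\in[\Gamma/m,\Gamma]$ for every edge. We make the flow on an edge an increasing function of its tension. For $p\ge2$ let
\[
K_p(x)=\begin{cases}\frac12(1+|x|)^{1-p}&x\le0,\\[2pt] 1-\frac12(1+x)^{1-p}&x\ge0,\end{cases}
\qquad\qquad
g_p(x)=\begin{cases}(1+|x|)^{-p}&x\le0,\\[2pt] (1+x)^{-1}&x\ge0,\end{cases}
\]
and let $\widehat K_p(x)=K_p(x)+(\eps/L^2)\int_{-\infty}^xg_p$. The function $K_p$ is a smooth step from $0$ to $1$. The added term keeps $\widehat K_p$ growing slowly to the right, which is needed for (R2). Put $q=L^3$.

Consider an edge with guess $0$, and drop the subscript $e$. Let $d=\eps\sigma$, $b=d+\mu/u$ and $u'=\mu/b<u$. Define
\[
\xi(t)=(u-u')\,\widehat K_q(t/d-2)+u'\,\widehat K_2(t/b).
\]
At tension $t$, the edge has \emph{flow} $x(t)=\xi(t)$, and it proposes a new unit and a new guess:
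\[
\hat\sigma=|t|+d+\mu/u,\qquad\qquad \hat x=\begin{cases}0&t\le2d,\\ u&t>2d.\end{cases}
\]
An edge with guess $u$ is treated through the reflection $(x,t)\mapsto(u-x,-t)$. That is, $x(t)=u-\xi(-t)$, the formula for $\hat\sigma$ is unchanged, and $\hat x$ is $u$ if $-t\le2d$ and $0$ otherwise. These flows are auxiliary quantities and need not form a circulation.

\begin{lemma}\label{lem:edge}
For every edge and every tension $t\in\RR$,
\[
(x(t)-x^*)(t-t^*)\ \ge\ \frac{\err(\hat x,\hat\sigma)}{12}+\frac{\mu|t^*|}{4\hat\sigma}-3\eps\,\err(\bar x,\sigma)-3\mu.
\]
\end{lemma}
\begin{proof}
The reflection preserves \eqref{eq:cs} and both sides of the inequality, so assume $\bar x=0$. Define $\xi_0$ like $\xi$, with $K$ in place of $\widehat K$, and let $\xi_1=\xi-\xi_0\ge0$. All three are evaluated at $t$. The $K_2$ term alone shows that
\begin{equation}\label{eq:interior}
\min\{\xi_0,\,u-\xi_0\}\ge u'\min\{K_2(t/b),\,1-K_2(t/b)\}=\frac{\mu}{2\hat\sigma}.
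\end{equation}
We also claim that
\begin{equation}\label{eq:tails}
\xi_0|t|\le\mu\quad\text{if }t\le0,\qquad\qquad(u-\xi_0)t\le\mu\quad\text{if }t\ge3d.
\end{equation}
In both cases the $K_2$ term contributes at most $\mu/2$, by the equality in \eqref{eq:interior}. The $K_q$ term contributes at most $ud\,2^{2-q}$. This is at most $\mu/2$, since $u\sigma/\mu\le2^{2L^2+3L}$ by (F1). Now expand
\[
(\xi-x^*)(t-t^*)=(\xi_0-x^*)t+(x^*-\xi_0)t^*+\xi_1(t-t^*).
\]

\step{First term}
It is at least $\frac13|x^*-\hat x|\hat\sigma-3dx^*-2\mu$. This follows in each of the four cases below, where the first and last use \eqref{eq:tails}.
\[
\begin{array}{l|l|l}
\text{Range}&\text{Lower bound on }(\xi_0-x^*)t&\text{Upper bound on }|x^*-\hat x|\,\hat\sigma\\ \hline
t\le0&x^*|t|-\mu&x^*|t|+dx^*+\mu\\
0<t\le2d&-2dx^*&3dx^*+\mu\\
2d<t\le3d&ut/2-3dx^*&3ut/2+\mu\\
t>3d&(u-x^*)t-\mu&4(u-x^*)t/3+\mu
\end{array}
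\]

\step{Second term}
By \eqref{eq:cs} it equals $|x^*-\xi_0||t^*|$, and $x^*\in\{0,u\}$ unless $t^*=0$. So \eqref{eq:interior} bounds it below by $\mu|t^*|/(2\hat\sigma)$. If $t\le2d$, then $\xi_0\le K_2(2)u=5u/6$. If $t>2d$, then $\xi_0\ge u/2$. So the term is also at least $|x^*-\hat x||t^*|/6$. We use the average of the two bounds.

\step{Third term}
It is nonnegative if $t\ge t^*$. Otherwise both $t/d-2$ and $t/b$ are at most $2nW/d\le2^{3L}$. Since $\int_{-\infty}^xg_p\le2(1+\ln(1+x^+))K_p(x)$, we get $\xi_1\le\eps\xi_0$. By \eqref{eq:tails},
\[
\xi_1(t^*-t)\le\eps\xi_0\bigl((t^*)^++t^-\bigr)\le\eps u(t^*)^++\mu.
\]

Add the three bounds. By \eqref{eq:cs}, $3dx^*+\eps u(t^*)^+\le3\eps x^*(\sigma+|t^*|)=3\eps\,\err(0,\sigma)$, and the lemma follows.
\end{proof}

We turn each edge $e=vw\in X$ into one arc. Let $\bar t=t_e(\bar y^X)$ and $h_e(0)=0$.
\begin{itemize}
\item If $\bar x_e=0$, the arc is $((w,X),(v,X))$ and $h_e'(\tau)=\sigma\,\xi(\bar t+\sigma\tau)$.
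\item If $\bar x_e=u$, the arc is $((v,X),(w,X))$ and $h_e'(\tau)=\sigma\,(\xi(-\bar t+\sigma\tau)-u)$.
\end{itemize}

\begin{lemma}\label{lem:regular}
These arcs and the subspace $\cA$ form a regular instance.
\end{lemma}
\begin{proof}
At most two arcs join any two coordinates, because $G$ is simple. For (R3), the functions are elementary and their parameters and inverse units are moderate. A moderate point of $\cA$ has moderate potential differences within each block, so it has a moderate representation $(y,z)$, which we can round.

Properties (R1) and (R2) are preserved by positive linear combinations. So it suffices to check them with $h_e''(\tau)$ replaced by $\widehat K_p'(x)$, where
\[
x=(\sigma\tau+c)/k,\qquad p\in\{2,q\},\qquad |c|\le3\sigma,\qquad k\ge\eps\sigma.
\]

\step{Property (R1)}
The derivative of $\ln\widehat K_p'(x)$ in $x$ has absolute value at most $p/(1+|x|)$, for $x\neq0$. Also
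\[
k(1+|x|)=k+|\sigma\tau+c|\ge\eps\sigma+\tfrac\eps4(\sigma|\tau|-3\sigma)=\tfrac{\eps\sigma}4(1+|\tau|).
\]
So the derivative in $\tau$ has absolute value at most $4q/(\eps(1+|\tau|))$. Over the range in (R1), the logarithm changes by at most $8q/(\eps Q)\le\ln2$.

\step{Property (R2)}
Let $I=\int_{x-\ell}^xg_p$ and $I'=\int_x^{x+\ell}g_p$. We show that $I\le(3+6\ln(1+2\ell))I'$ for all $x$ and all $\ell>0$.
\begin{itemize}
\item If $x\le0$, then $I\le g_p(x)\min\{\ell,1+|x|\}$, while $g_p\ge g_p(x)/2$ on $[x,1]$. Hence $I\le2I'$.
\item If $x>0$ and $1+x\ge2\ell$, then $I\le\ell/(1+x-\ell)\le3\ell/(1+x+\ell)\le3I'$.
\item If $x>0$ and $1+x<2\ell$, then $I\le2\ln(1+2\ell)$ and $I'\ge1/3$.
\end{itemize}
We have $(\eps/L^2)g_p\le\widehat K_p'\le q\,g_p$. An interval of length at most $2^L$ in $\tau$ has length at most $2^L/\eps$ in $x$. So the ratio in (R2) is at most $(qL^2/\eps)\cdot12L\le Q$.
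\end{proof}

\begin{lemma}\label{lem:solve}
In $\Ot(n\varrho^2)$ space and $\Ot(\sqrt n/\varrho)$ passes, we can find a potential $y$ such that the proposals at the tensions $t_e(y)$ satisfy
\[
\sum_e\err_e(\hat x_e,\hat\sigma_e)\le132\,\Gamma\qquad\text{and}\qquad\sum_e\frac{\mu_e|t_e^*|}{\hat\sigma_e}\le44\,\Gamma,
\]
provided that $\sum_e\mu_e\le2\Gamma$. Moreover, $2^{-2L}\le\hat\sigma_e\le2^{L-1}\max\{\sigma_e,1\}$ for every edge.
\end{lemma}
\begin{proof}
Let $a=a(y,z)$ be any point of $\cA$, and let $t_e=t_e(y)$. Since $x^*$ is a circulation, $\sum_ex_e^*(t_e-t_e^*)=0$. Combining this with \eqref{eq:tension}, and then using Lemma~\ref{lem:edge} and (F2),
\begin{equation}\label{eq:monotone}
\ip{\nabla F(a)}{a-a^*}=\sum_e(x_e(t_e)-x_e^*)(t_e-t_e^*)\ge\sum_e\Bigl(\frac{\err_e(\hat x_e,\hat\sigma_e)}{12}+\frac{\mu_e|t_e^*|}{4\hat\sigma_e}\Bigr)-9\Gamma.
\end{equation}
On the other hand, the optimality of $a^\lambda$ and the convexity of $R$ give
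\begin{equation}\label{eq:opt}
\ip{\nabla F(a^\lambda)}{a^\lambda-a^*}=\lambda\ip{\nabla R(a^\lambda)}{a^*-a^\lambda}\le\lambda\bigl(R(a^*)-R(a^\lambda)\bigr).
\end{equation}
By (F3), $R(a^*)\le M_0:=\Lambda nL$. Put $\lambda_0=\Gamma/M_0$. The right side of \eqref{eq:monotone} is at least $-9\Gamma$. So for $\lambda\ge\lambda_0$, the two displays imply $R(a^\lambda)\le M_0+9\Gamma/\lambda\le10M_0$.

We may therefore apply Theorem~\ref{thm:solver} with $M=10M_0$ and $T=\varrho^2$. Let $a=a(y,z)$ be its output. The right side of \eqref{eq:opt} is at most $\Gamma$ at $\lambda_0$, and $a$ is at negligible distance from $a^{\lambda_0}$. Hence $\ip{\nabla F(a)}{a-a^*}\le2\Gamma$. The last sum in \eqref{eq:monotone} is then at most $11\Gamma$, which gives both inequalities.

Finally, $\hat\sigma_e\ge\mu_e/u_e\ge2^{-2L}$. By (F1) and \eqref{eq:tension}, $\hat\sigma_e\le\sigma_e(2+\|a\|_1)+\Gamma\le2^{L-1}\max\{\sigma_e,1\}$.
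\end{proof}

\subsection{Refining a Frame}

\begin{tbox}
\textbf{\textsc{Refine}}\\
\textbf{Input:} A $\Gamma$-frame with $\Gamma\ge2^{1-L}$.\\
\textbf{Output:} A $(\Gamma/2)$-frame.\\[4pt]
Set $U\gets E$. While $U\ne\emptyset$, perform the following round.
\begin{enumerate}
\item Count $U$. Put $\mu_e=\Gamma/|U|$ for $e\in U$ and $\mu_e=\Gamma/m$ for $e\notin U$. Apply Lemma~\ref{lem:solve} to the input frame to get a potential $y$.
\item For each power of two $\sigma$, let $U_\sigma=\{e\in U:\sigma/2<\hat\sigma_e\le\sigma\}$. For each nonempty $U_\sigma$, viewed as an undirected graph with unit weights, compute a sparsifier $H_\sigma$.
\item Let $\kappa=|U|/(8L^3n)$. For each such $\sigma$, start from the partition $\{V\}$. While some part can be split into sets $A,A'$ with $H_\sigma$-weight less than $\kappa\min\{|A|,|A'|\}$ between them, split it.
\item For each $\sigma$ and each final part $A$, create a new block $X$ from the edges of $U_\sigma$ inside $A$. Set $V_X=A$, $\sigma_X=\sigma$ and $\bar y^X=y$. Give these edges the guesses $\hat x_e$, and remove them from $U$.
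\end{enumerate}
\end{tbox}

\begin{lemma}\label{lem:refine}
\textsc{Refine} makes at most $L$ rounds and outputs a $(\Gamma/2)$-frame.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:solve}, the new units lie between $2^{-2L}$ and $2^L(2^L/\Gamma)^L=(2^L/(\Gamma/2))^L\le2^{2L^2}$. So at most $4L^2$ values of $\sigma$ occur in a round.

\step{Number of rounds}
Charge the weight cut by each split to the vertices on its smaller side. A vertex is charged at most $\log_2n\le L$ times, and at most $\kappa$ each time. So the $H_\sigma$-weight between final parts is at most $\kappa nL$. This weight is half the sum of the cuts around the parts. By Proposition~\ref{prop:sparsify}, it therefore bounds the number of edges of $U_\sigma$ between parts. At most $4L^2\cdot\kappa nL=|U|/2$ edges remain in $U$, so there are at most $L$ rounds.

\step{Property (F1)}
There are at most $L\cdot4L^2\cdot n\le\Lambda n$ coordinates. Every edge of a new block $X$ has $|t_e(y)|\le\hat\sigma_e\le\sigma_X$.

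\step{Property (F2)}
Rounding $\hat\sigma_e$ up to a power of two at most doubles the error. By Lemma~\ref{lem:solve}, the total over all rounds is at most $264L\Gamma\le\Lambda\Gamma/2$.

\step{Property (F3)}
Fix a round and let $f=y^*-y$. For each new block $X$, let $z_X^*$ be a median of $f$ on $V_X$. The sum $\sum_{v\in V_X}|f_v-z_X^*|$ is the integral, over all thresholds, of the size of the smaller side into which the threshold splits $V_X$. No part can be split in Step~3, so that size is at most $1/\kappa$ times the $H_\sigma$-weight between the two sides. Sum over the parts, compare each threshold cut of $H_\sigma$ with the same cut of $U_\sigma$, and integrate. This gives
\[
\sum_{X:\,\sigma_X=\sigma}\ \sum_{v\in V_X}|f_v-z_X^*|\le\frac2\kappa\sum_{vw\in U_\sigma}|f_w-f_v|,
\]
where $X$ ranges over blocks of this round. For $e=vw$ we have $|f_w-f_v|=|t_e^*-t_e(y)|\le|t_e^*|+\hat\sigma_e$. Since $\mu_e=\Gamma/|U|$ on $U$, Lemma~\ref{lem:solve} shows that the round contributes at most
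\[
\frac2\kappa\sum_{e\in U}\Bigl(\frac{|t_e^*|}{\hat\sigma_e}+1\Bigr)\le\frac{90|U|}{\kappa}=720L^3n
\]
to $\|a^*\|_1$. The total over all rounds is at most $720L^4n\le\Lambda n$.
\end{proof}

\subsection{Recovering an Exact Flow}

An accurate frame determines the flow on all edges except some with $t_e^*=0$. We perturb the costs at the start so that these edges fit in memory.

\begin{lemma}\label{lem:perturb}
The costs can be replaced, edge by edge, by integers of $O(\log W+\log^3n)$ bits so that two properties hold. Every integral optimal circulation for the new costs is optimal for the old costs. Under any potential, at most $2n$ edges have new tension zero.
\end{lemma}
\begin{proof}
Number the ordered pairs of vertices, and let $\iota_e\in\{1,\dots,n^2\}$ be the number of $e$. Put
\[
k=2\lceil\log_2n\rceil+2,\qquad Y=4kn^{2k},\qquad\pi_e=\sum_{j=0}^{k-1}(Y\iota_e)^j,\qquad P=2k(k+n^2W)(Yn^2)^k.
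\]
The new cost is $Pc_e+\pi_e$. Every circulation has $0\le\sum_e\pi_ex_e<P$, which gives the first property.

Suppose more than $2n$ edges have tension zero. Ignoring directions, they contain a subgraph of minimum degree at least three, and hence a cycle of length at most $k$. The signed sum of the new costs around this cycle is zero. Since $|\sum\pm\pi_e|<P$, this forces $\sum\pm\pi_e=0$. The coefficient $\sum\pm\iota_e^j$ of $Y^j$ has absolute value below $Y/2$, so all $k$ coefficients vanish. This is impossible, because the Vandermonde vectors $(1,\iota_e,\dots,\iota_e^{k-1})$ of at most $k$ distinct edges are linearly independent.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Lemma~\ref{lem:perturb}, and let $W$, $L$, $x^*$ and $y^*$ refer to the new costs. The new $L$ is polynomial in the original $\log(nW)$.

\step{Computing the frames}
Start with a single block containing all vertices and edges, with reference potential zero, all guesses zero, and a unit in $[2nW,4nW]$. This is a $2^{L-2}$-frame. By Lemma~\ref{lem:refine}, $2L-2$ calls to \textsc{Refine} produce a $\Gamma$-frame with $\Gamma=2^{-L}$.

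\step{Reading off the flow}
Let $Z=\{e:\sigma_e\le\Lambda\Gamma\}$ in the last frame. For $e\notin Z$, (F2) gives $|x_e^*-\bar x_e|<1$, so $x_e^*=\bar x_e$ by integrality. For $e\in Z$, (F1), (F3) and \eqref{eq:tension} give $|t_e^*|\le\Lambda\Gamma(1+\Lambda n)<1$, so $t_e^*=0$. Hence $|Z|\le2n$ by Lemma~\ref{lem:perturb}.

In one pass, store $Z$ and the net flow that the guesses outside $Z$ send into each vertex. In memory, find integral flows on $Z$ that complete these guesses to a circulation. They exist, since $x^*$ is one such completion. The result satisfies \eqref{eq:cs}, so it is optimal.

\step{Space and passes}
There are $O(L^2)$ rounds in total. For each round we keep $|U|$, the potential $y$ and at most $4L^2$ partitions of $V$, which takes $\Ot(n)$ bits. When an edge is read, we replay these records to compute its block and guess in every frame so far, and whether it belongs to the current $U$. The records and the flows on $Z$ form the output string. Each round makes one call to Lemma~\ref{lem:solve} and $O(1)$ further passes, and the splits in Step~3 are found by enumeration in $\Ot(n)$ space. The totals are $\Ot(n\varrho^2)$ space and $\Ot(\sqrt n/\varrho)$ passes.
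\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:mpc}]
Take $\varrho=\sqrt{S/n}$. A pass computes only sums, lists of largest items, sparsifiers, or the set $Z$. One machine runs the algorithm. To simulate a pass, it sends its state down a binary tree of machines, and the summaries are merged up the tree. Each merge of sparsifiers is done with accuracy $1+O(1/L)$, as in merge-and-reduce. A pass therefore costs $O(\log n)$ rounds.
\end{proof}

\section{Open Problems}\label{sec:open}

\paragraph{Fewer Passes in Near-linear Space.}
Our lists need $\Ot(n\varrho^2)$ space, so they give no gain over $\sqrt n$ passes when the space is $\Ot(n)$. Reachability and shortest paths can be solved in $n^{1/3+o(1)}$ passes in that space~\cite{HLMT26}. Can minimum-cost flow be solved there in $n^{1/2-\Omega(1)}$ passes?

\paragraph{Parallel Depth.}
The passes of \textsc{PrunedStep} aggregate information over the edges, and the sequential work lies in minimizing the model. When $\varrho$ is a small power of $n$, the model is sparse and few of its coordinates need to move far. Can it be minimized in depth $\varrho^{1-\Omega(1)}$ with $n\cdot\poly(\varrho,L)$ work? This would be a step towards a flow analogue of the parallel algorithms of \cite{ABPGS26}.

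\end{document}
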